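\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainlem}[thm]{Main Lemma}
\newtheorem{pro}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{block}[thm]{}

\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem*{notation}{Notation and conventions}
\newtheorem*{contents}{Contents}
\newtheorem{step}{Step}

\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}

\begin{document}
\title{\bf Homology of Hurwitz spaces over curves of positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Y$ be a smooth, projective curve of genus $\geq 1$. Kanev proved that the Hurwitz space of degree $d$ coverings of $Y$ with monodromy group $S_d$, $n$ simple branch points and at most one special fiber is irreducible for $n\geq 2d-2$. Equivalently, its branch map to the configuration space is an isomorphism on $H_0$. We prove that the branch map is an isomorphism on $H_i(-;\QQ)$ whenever $n\geq 130i+140$. Any number of special fibers is allowed, and the range is independent of these fibers, of $Y$ and of the degree $d$. The theorem follows from integral homological stability, in the same range, for coverings of bordered surfaces of positive genus.
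\end{abstract}

\section*{Introduction}
Fix a smooth, connected, projective complex curve $Y$ of genus $g\geq 1$, an integer $d\geq 2$, and a list $\mathbf e=(\underline e^1,\ldots,\underline e^k)$ of $k\geq 0$ partitions of $d$. Let $\mathcal H^0_{d,n,\mathbf e}(Y)$ be the space of degree $d$ coverings of $Y$ with monodromy group $S_d$, with $n$ simple branch points, and with $k$ further, labeled points over which the ramification is given by $\mathbf e$. We assume that the total ramification is even. The branch map
\[
\mathcal H^0_{d,n,\mathbf e}(Y)\longrightarrow \Conf_{n,k}(Y)
\]
to the space of $n$ unlabeled and $k$ labeled distinct points is finite and \'etale. So the Hurwitz space is irreducible exactly when this map is an isomorphism on $H_0$.

For $k=0$ irreducibility was obtained by Graber, Harris and Starr \cite{GHS} when $n\geq 2d$. Kanev \cite{Ka} lowered the bound to $\max\{2,2d-4\}$, and to $\max\{2,2d-6\}$ for $g=1$. He also treated $k=1$ when $n\geq 2d-2$; see Vetro \cite{Ve} for a bound which involves the special fiber. For $k=0$ no dependence on $d$ is needed: as Bujokas \cite{Bu} pointed out, the theorem of Gabai and Kazez \cite{GK} gives irreducibility for all even $n>0$.

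The study of the stable homology of Hurwitz spaces was begun by Ellenberg, Venkatesh and Westerland \cite{EVW}. Landesman and Levy proved homological stability and computed the stable rational homology, first over the line \cite{LL1} and then over punctured curves of any genus \cite{LL2}. Their range is $n>Ii+J$, where $I$ and $J$ depend on $d$, and the same is true of the applications made by Bianchi \cite{Bi}. For coverings of the line, explicit slopes are studied by Ma \cite{Ma}, and low degree questions by Wen \cite{We}.

We show that over a curve of positive genus the dependence on $d$ disappears in every homological degree. Our main result, Theorem~\ref{main}, says that
\[
H_i(\mathcal H^0_{d,n,\mathbf e}(Y);\QQ)\ \cong\ H_i(\Conf_{n,k}(Y);\QQ)\qquad\text{for }n\geq 130i+140,
\]
for all $d$, $g\geq 1$ and $\mathbf e$. It rests on Theorem~\ref{stab}, which gives integral homological stability in the same range over bordered surfaces of positive genus, for every transitive monodromy group containing a transposition. No such statement holds over $\mathbb P^1$, where for $k=0$ the Hurwitz space is empty if $n<2d-2$. The linear order of the range cannot be improved (Remark~\ref{sharp}). We do not determine the optimal constants. In particular, for $i=0$ and $n<140$ our theorem does not recover the results quoted above.

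As in \cite{GHS} and \cite{Ka}, the basic objects are pairs of adjacent branch points with equal monodromy. Main Lemma~\ref{ml} says that the complex of redundant pairs is acyclic in a range independent of $d$. To prove it we filter by the degree of a component lying over a nonseparating annulus. This reduces the problem to coverings which are cut open along few circles, and along these circles a Euclidean algorithm produces redundant pairs from boundedly many branch points. Optimizing the preimage of a curve is an idea from the classification of branched coverings \cite{BE,GK}. The passage from acyclic complexes to stability is Quillen's argument, in the form used in \cite{HW}. The work of Landesman and Levy enters only at the end, through the stable rational homology for the disc.

\begin{notation}
In Sections 1--3, $\Sigma$ is a compact, connected, oriented surface with nonempty boundary. We write $\Conf_n(\Sigma)$ for the space of $n$-element subsets of its interior, and $\Br_n$ for the fundamental group of this aspherical space. Coverings may be disconnected. We put $t^h=h^{-1}th$. Homology has integer coefficients unless others are shown. All filtrations are finite, so $H_j$ of a filtered complex vanishes if $H_j$ of every graded quotient does.
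\end{notation}
\begin{contents}
1. Positions of arcs,\; 2. The main lemma,\; 3. The case of bordered surfaces,\; 4. The case of projective curves.
\end{contents}

\section{Positions of arcs}

\begin{block}
Let $P$ be a set of $n$ interior points of $\Sigma$, and let $\pi:X\to\Sigma$ be a covering of degree $d$, simply branched over each point of $P$ and unbranched elsewhere. Let $J\subset\partial\Sigma$ be an interval. A \emph{tether} at $J$ is a simple arc from $J$ to a point of $P$, otherwise disjoint from $P\cup\partial\Sigma$. Its \emph{label} is the associated local monodromy, a transposition of the sheets over $J$.

To \emph{remove} some points of $P$ is to cut $\Sigma$ along disjoint tethers ending at them. Equivalently, one deletes a disc which contains them and meets $\partial\Sigma$ in an interval. The cut surface is isotopic to $\Sigma$ and inherits a covering. If the tethers start on $J$, the part of $J$ to their left is again called $J$. Up to isotopy, removing one point cuts $X$ along one properly embedded arc.
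\end{block}

\begin{block}
Let $\Gamma$ be a finite union of disjoint, properly embedded arcs in $\Sigma$. The components of $\Sigma-\Gamma$ are its \emph{regions}. A \emph{position} of $\Gamma$ is its image under a diffeomorphism isotopic to the identity relative to $\partial\Sigma$, taken up to isotopy relative to $\partial\Sigma\cup P$. A position may pass through points of $P$, and their number is its \emph{degree}. Each such point gives two \emph{faces}: one pushes the arc off the point, which then joins the region on one side or the other.

In $\Conf_n(\Sigma)$ the condition that a point lies on $\Gamma$ defines two-sided hypersurfaces with normal crossings. The positions index the resulting strata of the universal covering. Each of these strata is contractible, being the universal covering of a product of configuration spaces of regions and intervals; here one uses that the braid groups of the regions inject into $\Br_n$ \cite{PR}. Thus the positions are the cells of a dual cube complex $Q$, and every subcomplex of $Q$ is homotopy equivalent to the union of the corresponding strata.
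\end{block}

\begin{lem}\label{contr}
The complex $Q$ is contractible. Suppose moreover that $\Sigma$ is a disc, and consider a property of a region $D$ which persists when $D$ is enlarged and holds when $D$ contains $P$. Then the positions in which $D$ has this property form a contractible subcomplex.
\end{lem}
\begin{proof}
The universal covering of $\Conf_n(\Sigma)$ is contractible, which gives the first claim. For the second, choose an isotopy $\psi_s$, $s\geq 0$, fixing $\partial\Sigma$, such that the sets $\psi_s(D)$ increase and exhaust the interior of $\Sigma$. The action of $\psi_s^{-1}$ on the universal covering maps the union of the strata in question into itself, and eventually moves any compact set into it.
\end{proof}

We often use the lemma as follows. Suppose that a contractible cube complex is assigned to each cell of a chain complex, compatibly with faces. Then the total complex is quasi-isomorphic to the original one. We call this adjoining a \emph{contractible choice}.

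\begin{block}
Let $D$ be a region which is a disc, and let $\Pi$ be a partition of the fiber over a point of $D\cap\partial\Sigma$. We say that $D$ \emph{respects} $\Pi$ if the monodromy group of $D$ maps each block to itself. In that case $\Pi$ can be transported unambiguously to every fiber over $D-P$.

Now let $\Sigma$ be a disc with $p$ branch points, and let $\Gamma$ be one arc $\gamma$. Call one region $D$ and the other one the outer region. Let $W$ be the quotient of the cellular chain complex of $Q$ spanned by the positions with no branch point in the outer region. Estimates of the following kind are familiar for arc complexes; compare \cite{HW} and \cite[Proposition~3.2]{We}.
\end{block}

\begin{lem}\label{W}
\textup{(i)} The positions in which $D$ does not respect a given partition span a subcomplex of $W$ with no homology below degree $p-1$.

\textup{(ii)} Let $\Pi_0$ have $l+1$ blocks. The positions in which $\Pi_0$ and the monodromy of $D$ together connect all sheets span a subcomplex of $W$ with no homology below degree $p-l$.
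\end{lem}
\begin{proof}
If $p>0$ then $W$ is acyclic, since by Lemma~\ref{contr} it is the relative chain complex of a pair of contractible complexes.

Let $W_\Pi$ be the quotient of $W$ spanned by the positions in which $D$ respects $\Pi$. Call a point on $\gamma$ bad if adding it to $D$ destroys this property. Adding a good point to $D$ does not change which of the others are bad. Orient $\gamma$ and filter $W_\Pi$ by the number $m$ of points from the first bad one onwards. A graded quotient is a sum of complexes $W$ for discs from which these $m$ points have been removed, shifted by $m$. It is acyclic unless $m=p$. So $W_\Pi$ has homology only in degree $p$, and (i) follows.

For $\Pi$ coarser than or equal to $\Pi_0$, let $W^\Pi\subset W_\Pi$ be spanned by the positions in which $\Pi$ is the finest such partition respected by $D$. The quotient $W_\Pi/W^\Pi$ is filtered by complexes $W^{\Pi'}$ with $\Pi'$ strictly finer than $\Pi$. By induction, $W^\Pi$ has no homology below degree $p-(\#\Pi_0-\#\Pi)$. For $\#\Pi=1$ this is (ii).
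\end{proof}

\begin{block}
Let $A$ be a rectangle carrying a covering with $\beta$ simple branch points. Suppose that the coverings over its two ends are identified, so that we get a covering of an annulus. Let $\gamma_0,\gamma_1$ be parallel arcs joining the ends. Let $V(A)$ be the complex spanned by their positions such that the two outer regions contain no branch point and the middle region gives a connected covering of an annulus. Faces which put a point into an outer region count as zero.
\end{block}

\begin{lem}\label{V}
The complex $V(A)$ has no homology below degree $\beta/4$.
\end{lem}
\begin{proof}
If $V(A)\neq 0$, the covering of the annulus is connected and has Euler characteristic $-\beta$, so it has at most $\beta+2$ boundary circles. We may assume that at most $\beta/2+1$ of them lie on the side of $\gamma_0$. Filter by the number $m$ of points on $\gamma_0$. In a graded quotient the position of $\gamma_0$ is fixed. Let the monodromy along its inner side have $l+1$ cycles. Then $l\leq\beta/2+m$. Also $l\leq\beta-m$, since the remaining points must connect these cycles. So $l\leq 3\beta/4$. By Lemma~\ref{W}(ii) there is no homology below degree $m+(\beta-m)-l\geq\beta/4$.
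\end{proof}

\section{The main lemma}

\begin{block}
Fix an interval $I\subset\partial\Sigma$. A \emph{pair system} of length $q\geq 0$ is an isotopy class of $2q$ disjoint tethers at $I$, whose labels from left to right have the form $t_1,t_1,\ldots,t_q,t_q$. Its faces are obtained by forgetting one pair. It is \emph{redundant} if removing its points does not change the monodromy group. The redundant pair systems, graded by length, span a chain complex $C(X)$ whose differential is the alternating sum of the faces. They form a family with the following property.

\smallskip\noindent
(R) \emph{If two adjacent pairs with the same label can be inserted into a member of the family, then inserting just one of them gives a member of the family.}

\smallskip\noindent
Indeed, the pair which is not removed still contributes the common label to the monodromy group.
\end{block}

\begin{mainlem}\label{ml}
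Suppose that $\Sigma$ has genus $\geq 1$ and $X$ is connected. Then $H_j(C(X))=0$ for $n>130j+10$.
\end{mainlem}

The proof is an induction over a larger class of complexes.

\begin{dfn}
A \emph{diagram} on a covering $X\to\Sigma$ consists of the following data.
\begin{enumerate}
\item[(a)] A family $\mathcal F$ of pair systems, closed under faces and satisfying (R).
\item[(b)] A system of arcs $\Gamma$, disjoint from $I$, all of whose regions are discs.
\item[(c)] For each region, a partition of the fiber over one of its points on $\partial\Sigma-I$.
\item[(d)] Some disjoint \emph{walls}. A wall is a simple closed chain, made alternately of arcs of $\Gamma$ and of boundary circles (its \emph{holes}), which misses $I$ and does not separate $\Sigma$. Its two sides are called front and back.
\item[(e)] For each arc of a wall, a set of \emph{frozen} sheets over one of its ends. The lifts of the arc which start there are called frozen too.
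\end{enumerate}
A \emph{cell} is a system $\tau\in\mathcal F$ together with a position of $\Gamma$ in the surface cut along $\tau$. Its degree is the length of $\tau$ plus the degree of the position, and it has the faces of both. A cell is \emph{admissible} if every region of the cut surface respects its partition and no frozen lift passes through a ramification point.
\end{dfn}

\begin{block}
Failure of the first condition of admissibility is inherited by faces, and so is validity of the second. Hence the admissible cells span a chain complex, in which inadmissible faces count as zero. It is the direct sum of its \emph{pieces}, which are spanned by the classes of admissible cells connected by the face relation.

All cells of a piece transport the partitions to the boundary intervals of the regions in the same way. A transposition over such an interval is \emph{live} if it preserves each block. A sheet is \emph{dead} if it forms a block by itself. All cells of a piece also have isotopic frozen lifts. Let $X^\circ$ be $X$ cut along these lifts, and call its components \emph{colors}. A color \emph{touches} a wall if its boundary contains a side of a frozen lift of that wall. We attach the following numbers to a piece.
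\begin{itemize}
\item $r_1$ and $r_0$ count the colors which do and do not touch a wall.
\item $r$ counts the colors without dead sheets.
\item $f$ counts the circles of $\partial X^\circ$ containing a front side of a frozen lift.
\item $b$ counts those components of the part of $\partial X^\circ$ over the backs of the walls which contain a side of a frozen lift. Here the back of a wall consists of the back sides of its arcs and the back halves of its holes.
\end{itemize}
A \emph{spare strip} is a region $A$, not containing $I$, with two boundary intervals (its ends) on a boundary circle $o$ over which $\pi$ is trivial, such that $o$ and an arc joining the ends inside $A$ could serve as a further wall. From now on we consider only pieces with the following properties.
\begin{enumerate}
\item[(A)] At each end of an arc of a wall, the frozen sheets form a union of blocks for each of the two adjacent regions.
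\item[(B)] No color touches two walls.
\item[(C)] There are at least $2n+r_0$ spare strips, with distinct circles $o$.
\end{enumerate}
A color which touches a wall has constant degree over the complement of that wall, by (B) and because this complement is connected. So it contains equally many front and back sides of frozen lifts. In particular it contains one of each, and $b\geq r_1$. This is where positive genus is used. The \emph{weight} of the piece is the nonnegative integer
\[
\Psi=3f+12(b-r_1)+6r+4r_0 .
\]
\end{block}

\begin{pro}\label{key}
If a piece $K$ satisfies $n>130j+\Psi$, then $H_j(K)=0$.
\end{pro}

\begin{proof}[Proof of Main Lemma~\ref{ml}, assuming Proposition~\ref{key}]
Take $2n+1$ disjoint parallel copies of a nonseparating simple closed curve avoiding $P$, and delete a small open disc centered on each. Then $C(X)$ is a retract of the analogous complex for the new surface. Indeed, filling the discs in gives a map in one direction, and cutting along arcs from the new circles to the old boundary gives a section of it. So we may work on the new surface.

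Thicken what remains of each curve to a strip, and complete the sides of the strips to a system $\Gamma$ as in (b). Let $\mathcal F$ be the family of redundant systems, give every partition a single block, and take no walls. Every cell is admissible, and by Lemma~\ref{contr} the complex of cells is quasi-isomorphic to $C(X)$. Conditions (A)--(C) hold, and $\Psi=6+4=10$.
\end{proof}

\begin{block}\label{ind}
We prove Proposition~\ref{key} by induction on $(j,n,\Psi)$ in lexicographic order. Fix $K$ and $j$ satisfying its hypothesis.

Removing a point along a tether which crosses no arc of a wall cuts $X^\circ$ along one arc and reconnects two strands of its boundary. So each of $f,b,r,r_0$ grows by at most one, and $r_1$ does not decrease. At most one spare strip is lost. Thus (A)--(C) persist, and $n-\Psi$ drops by at most $26$. The same applies to points lying on an arc of a wall, since pushing the arc off them does not change $X^\circ$. The induction hypothesis therefore gives:

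\smallskip\noindent
(*) \emph{If $s\geq 1$, a piece obtained from $K$ by removing at most $5s$ points has no homology in degrees $\leq j-s$.}

\smallskip
Let $J\subset\partial\Sigma$ be a short interval disjoint from $I$ and $\Gamma$. Let $\delta$ be a family of disjoint tethers at $J$ with live labels. Denote by $K_\delta$ the complex spanned by the cells on the surface cut along $\delta$ which become cells of $K$ when the removed points are put back. It is a sum of pieces and maps to $K$. Let
\[
P_J(t_1,\ldots,t_m)\subset H_j(K)
\]
be the sum of the images of $H_j(K_\delta)$ over all $\delta$ with labels $t_1,\ldots,t_m$, read from right to left. If some $t_l$ is not live, we define it to be zero. The same notation is used for any other piece in place of $K$.

These subgroups are invariant under braid moves of the sequence of labels, since $K_\delta$ depends only on a disc neighborhood of $\delta$. They can only grow when a label is omitted. They are unchanged when $J$ is moved along $\partial\Sigma-(I\cup\Gamma)$.
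\end{block}

\begin{lem}\label{gen}
Let $K'$ be a piece obtained from $K$ by removing at most three points, and let $y$ be a sheet over $J$. Let $K''$ be the quotient of $K'$ obtained by splitting off $\{y\}$ as a block in the partition of the region containing $J$. Then the kernel of $H_j(K')\to H_j(K'')$ is the sum of the $P_J(t)$ with $t$ moving $y$.
\end{lem}
\begin{proof}
The kernel $N$ of $K'\to K''$ is spanned by the cells in which this region $D$ does not respect the new partition. Adjoin to such a cell a position of an arc in $D$, cutting off a half-disc around $J$, such that the half-disc does not respect the new partition either. This is a contractible choice by Lemma~\ref{contr}.

Filter by the number $p\geq 1$ of points in the half-disc or on the new arc. A graded quotient is a sum of complexes $K'_\delta\otimes W'$, where $\delta$ removes these $p$ points and $W'$ is as in Lemma~\ref{W}(i). For $p\geq 2$ we have $3+p\leq 5(p-1)$, so its $H_j$ vanishes by (*). Hence $H_j(N)$ is generated by the terms with $p=1$. These are the groups $H_j(K'_\delta)$ for single tethers whose label is live and moves $y$.
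\end{proof}

\begin{lem}\label{slide}
Let $1\leq m\leq 4$, and let $K'$ be a piece obtained from $K$ by removing at most $4-m$ points. Write $t^{(m)}$ for $t$ repeated $m$ times. Let $J$ be next to an end of an arc $\gamma$ of $\Gamma$. The following hold in $H_j(K')$.

\textup{(i)} Let $J'$ be next to the same end, on the other side of $\gamma$. If $t$ moves no frozen sheet of $\gamma$, then $P_J(t^{(m)})\subset P_{J'}(t^{(m)})$.

\textup{(ii)} Let $J'$ be next to the other end, on the same side of $\gamma$. Then $P_J(t^{(m)})\subset\sum P_{J'}(u^{(m)})$, where $u$ runs over the transpositions of sheets of the same color as those of $t$. If $t$ moves two frozen sheets, one needs only the $u$ obtained from $t$ by transport along the frozen lifts.
\end{lem}
\begin{proof}
Let $\delta$ be a family of tethers at $J$ with labels $t^{(m)}$, where $t$ is live. We may picture its points as lying close to the end of $\gamma$.

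(i) Send a cell of $K'_\delta$ to the cell of $K'$ in which $\gamma$ has been moved onto the nearest of these points. This cell is admissible, since $t$ moves no frozen sheet. We obtain a chain homotopy from $K'_\delta\to K'$ to the map which puts the point on the other side of $\gamma$. If $t$ is not live there, the latter map is zero. Otherwise repeat with the remaining points.

(ii) Take a disc neighborhood of $\delta$ and slide its foot from $J$ onto $\gamma$. Let $\widetilde K$ be the complex spanned by the cells of $K'$ equipped with a disc which contains exactly these $m$ points, lies in the region on the given side of $\gamma$, and is attached to $\gamma$ along an interval free of branch points. Faces retain the disc. We keep only the cells connected by the face relation to those coming from $K'_\delta$. The map $K'_\delta\to K'$ factors through $\widetilde K$. In all cells of $\widetilde K$ the disc has monodromy group of order two and its ramification points have the same color. If its two sheets were attached to frozen lifts, they remain attached to the same lifts.

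Filter $\widetilde K$ by the number $p$ of points on $\gamma$ between the disc and the other end. Cut along that part of $\gamma$ and delete the disc. This identifies a graded quotient with a sum of pieces obtained from $K'$ by removing $m+p$ points, shifted by $p$. For $p\geq 1$ we have $4+p\leq 5p$, so its $H_j$ vanishes by (*). Hence $H_j(\widetilde K)$ is generated by the terms with $p=0$, and in these the foot of the disc can be slid onto $J'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
We treat three possibilities in turn.

\begin{step}
\emph{Every color has a dead sheet.} Call a point on $\Gamma$, or a pair of $\tau$, \emph{stuck} if the faces it gives are all inadmissible. Adding points with live monodromy to a region does not affect this property. So a stuck point or pair is present, and stuck, in every cell of $K$.

If a point is stuck, replace it by a small boundary circle which divides its arc in two. This identifies $K$ with a piece having $n-1$ points and the same weight, shifted by one, so $H_j(K)=0$. If a pair is stuck, filter by the number $s\geq 1$ of pairs from the first stuck one onwards. A graded quotient is a sum of pieces with $2s$ points removed, shifted by $s$. Their families $\mathcal F$ consist of the systems which, followed by these $s$ pairs, lie in the old family. Again $H_j(K)=0$, by (*).

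Otherwise $K$ contains a cell of degree zero. For this cell $X^\circ$ is glued, along the lifts which are not frozen, from the components of the coverings of the regions. Dead sheets are components of degree one. Since $n>0$, some sheet is not dead, while its color does contain a dead sheet. So some lift which is not frozen has a dead sheet on one side and a sheet $y$ which is not dead on the other. Take $J$ next to an end of the corresponding arc, on the side of $y$.

A live transposition $t$ moving $y$ moves no frozen sheet, by (A), and is not live on the other side. So $P_J(t)=0$ by Lemma~\ref{slide}(i). By Lemma~\ref{gen}, $H_j(K)$ injects into $H_j(K'')$, where $y$ has been made dead. The pieces of $K''$ have the same $n$ and $\Psi$ and more dead sheets. Descending induction on the number of dead sheets gives $H_j(K)=0$.
\end{step}

\begin{step}
\emph{Some color $\kappa$ without dead sheets touches no wall.} We build a wall for it. Choose a spare strip $A$ with circle $o$, and a sheet of color $\kappa$ over $o$. Since $\pi$ is trivial over $o$, identifying the ends of $A$ gives in each cell a covering of an annulus. Let $L$ be the set of sheets over $o$ in the component containing the chosen sheet. It can only grow on passing to a face. So it suffices to prove $H_j(K_L)=0$, where $K_L$ is the subquotient spanned by the cells with a given $L$. Call a branch point in $A$ \emph{inner} if this component is ramified over it, and \emph{outer} otherwise.

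Disregard the outer points. Adjoin to each cell of $K_L$ a position, relative to the inner points, of two parallel arcs joining the ends of $A$, such that the middle region already gives a connected covering of an annulus with sheets $L$. This is a contractible choice by Lemma~\ref{contr}. Filter by the number $\beta$ of inner points on or between the two arcs. These points lie in a smaller rectangle $A'$. In a graded quotient no face changes the isotopy class of $A'$ relative to its $\beta$ points, or the covering of $A'$ with sheets $L$. So the quotient is a sum of complexes
\[
E\otimes V(A'),
\]
where $E$ is spanned by a connected class of cells of $K_L$ equipped with such a rectangle.

Fix an arc $\omega$ joining the ends of $A'$ and passing through its $\beta$ points. Adjoin to each cell of $E$ a position of $\omega$ in $A$ relative to the outer points, all inner points being kept fixed. This is again a contractible choice. Now replace the $\beta$ points by holes, so that $\omega$ and $o$ form a new wall. Freeze its lifts lying in the chosen component. Give both halves of $A$ the old partition, refined by the division of the sheets into $L$ and its complement.

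The resulting complex is a sum of pieces of this new diagram. Indeed, points may leave $A$ freely, because $A'$ keeps the sheets of $L$ connected. A point may enter $A$ exactly if the refined partition remains respected. A point of $A$ may move onto $\omega$ exactly if it is outer.

The color $\kappa$ is replaced by colors which all touch the new wall and no other, and (A)--(C) hold. The connected covering of the annulus given by $A'$ has at most $\beta+1$ boundary circles on either side. Hence $f$ and $b$ grow by at most $\beta+1$, and the number of colors replacing $\kappa$ is between $1$ and $\beta+1$. So the new pieces have
\[
n'=n-\beta,\qquad \Psi'\leq\Psi+3(\beta+1)+12\beta+6\beta-4=\Psi+21\beta-1 .
\]
Thus $n'-\Psi'>130(j-\beta/4)$. By induction, $E$ has no homology in degrees $\leq j-\beta/4$; when $\beta=0$ we use that $\Psi'<\Psi$. By Lemma~\ref{V}, $H_j(E\otimes V(A'))=0$.
\end{step}

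\begin{step}
\emph{Some color $\kappa$ without dead sheets touches a wall.} It contains the front side of a frozen lift. Take $J$ next to an end of the corresponding arc, on the front side, and call $0$ the sheet of this lift over $J$. Following $\partial X^\circ$ from a sheet over $J$ to its next passage over $J$ defines a permutation $\theta$. Identify the cycle of $\theta$ through $0$ with $\ZZ/\ell$, so that $\theta$ adds $1$. A \emph{chord} is a transposition of two sheets of this cycle, and its \emph{length} is their cyclic distance.

First, under the hypothesis of Lemma~\ref{slide}, and with $\theta$ computed for the piece in question, we have
\begin{equation}\label{rot}
P_J(t^{(m)})=P_J((t^\theta)^{(m)}).
\end{equation}
To see this, follow the two sheets of $t$ along $\partial X^\circ$. They stay over the wall, so they never pass over $I$. At an end of an arc a live transposition moves two frozen sheets or none, by (A). In the first case both sheets turn along the arc and we apply Lemma~\ref{slide}(ii). In the second case both pass the end and we apply Lemma~\ref{slide}(i). If the transposition ceases to be live, then $P_J(t^{(m)})=0$. This proves one inclusion in \eqref{rot}, and the other follows since $\theta$ has finite order.

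Let $K'$ be either $K$, or a piece of $K_\delta$ where $\delta$ consists of two tethers at $J$ labeled by the same chord. Removing such a pair changes neither $\theta$ nor the colors, because the two sheets involved lie on one boundary circle. So $K'$ has weight $\Psi$ and at least $n-2$ points. We claim that
\begin{equation}\label{pairs}
H_j(K')=\sum_{t\text{ a chord}}P_J(t,t).
\end{equation}
Each of the following operations on $K'$ gives pieces with at least $n-3$ points and weight at most $\Psi-3$. Their $H_j$ therefore vanishes by induction.
\begin{enumerate}
\item[(1)] Make a sheet of $\kappa$ dead. Then $r$ drops.
\item[(2)] Remove a point whose live label joins $0$ to another cycle of $\theta$. By (A) both sheets are frozen, so $f$ drops by one. The colors are unchanged.
\item[(3)] Remove a point labeled by a live chord through $0$, in case this disconnects $\kappa$. Both sheets are frozen, so each of $f,r_1,r$ grows by one. The weight changes by $3-12+6$.
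\item[(4)] Remove such a point in case $\kappa$ stays connected, and make a sheet of $\kappa$ dead. The weight changes by at most $3-6$.
\end{enumerate}
None of these changes $b$, since $J$ is on the front side.

By (2) and \eqref{rot}, $P_J(t)=0$ if $t$ joins a sheet of $\ZZ/\ell$ to a sheet outside it. So by (1) and Lemma~\ref{gen}, $H_j(K')$ is the sum of the $P_J(t)$ over all chords. We show by induction on the length $a$ of $t$ that $P_J(t)$ lies in the right side of \eqref{pairs}. By \eqref{rot} we may take $t=(0\;a)$.

Removing a point labeled $t$ splits $\ZZ/\ell$ into two cycles. The first consists of $1,\ldots,a-1$ and one sheet $y$ of $t$. The second contains the other sheet $y'$ of $t$. By (3), (4) and Lemma~\ref{gen}, $P_J(t)$ is the sum of the $P_J(t,u)$ with $u$ moving $y$. Recall that $P_J(t,u)\subset P_J(u)$. If the other sheet of $u$ is outside $\ZZ/\ell$, this group is zero. If it is in the first cycle, $u$ is a shorter chord. If it is in the second cycle, apply \eqref{rot} to the pieces from which the point labeled $t$ has been removed, so as to replace $u$ by a transposition joining $y'$ to the first cycle. Now either $u=t$ or $u$ is a shorter chord. This proves \eqref{pairs}.

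Applying \eqref{pairs} twice, we find that $H_j(K)$ is the sum of the groups $P_J(t,t,u,u)$ with $t,u$ chords. Braid moves interchange the two pairs, and also replace $u$ by $u^t$. By \eqref{rot} we may rotate either chord. If the lengths are $a<a'$, arrange that $t=(0\;a)$ and $u=(0\;a')$; then $u^t$ has length $a'-a$. The Euclidean algorithm therefore gives
\[
H_j(K)=\sum_{t\text{ a chord}}P_J(t^{(4)}).
\]

Finally we carry the four points to $I$. Lemma~\ref{slide}(ii) lets us travel around the boundary of any region. By (B), Lemma~\ref{slide}(i) lets us cross any arc which does not belong to the wall touched by $\kappa$. That wall does not separate $\Sigma$. Hence $H_j(K)$ is generated by the images of groups $H_j(K_\delta)$, where $\delta$ consists of four tethers with equal labels at an interval adjacent to $I$. Adding two of these tethers to the pair system of a cell of $K_\delta$ gives a cell of $K$, by (R). This operation is a null-homotopy of $K_\delta\to K$. So $H_j(K)=0$.
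\end{step}
This proves the proposition, and with it the main lemma.
\end{proof}

\section{The case of bordered surfaces}
In this section $\Sigma$ has genus $\geq 1$. Let $G\subset S_d$ be a transitive group containing a transposition $x$. All transpositions of $G$ are conjugate in $G$, since they generate a product of symmetric groups whose factors are permuted transitively.

For a covering $X$ with monodromy group $G$, let $C_x(X)\subset C(X)$ be spanned by the systems all of whose labels equal $x$. To pass from $C(X)$ to $C_x(X)$ we need a homological version of Kanev's main lemma \cite{Ka}, by which the label of a pair may be conjugated by the monodromy of its complement. The argument is modeled on the use of point pushing in \cite{KLS}.

\begin{pro}\label{Cx}
$H_j(C_x(X))=0$ for $n>130j+10$.
\end{pro}
\begin{proof}
We use induction on $j$. For a redundant system $\sigma$ let $X_\sigma$ be the covering obtained by removing its points. Filter $C(X)$ by the length $s$ of the final segment $\sigma$ which starts at the first pair not labeled $x$. The first step of the filtration is $C_x(X)$. The other graded quotients are sums of complexes $C_x(X_\sigma)$, shifted by $s$. For $s\geq 2$ their $H_{j+1}$ vanishes by induction. Since $H_j(C(X))=0$, it follows that $H_j(C_x(X))$ is generated by the images of the groups $H_j(C_x(X_e))$, where $e$ is a single redundant pair. We show that these images are zero.

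Let $\Lambda$ be the fundamental group of the base of $X_e$ minus its branch points, based at the right end of its interval $I$. Enclose the two points of $e$ in a small disc near this base point. Pushing the disc along loops gives an action $\lambda\mapsto\phi_\lambda$ of $\Lambda$ on the isotopy classes of tether systems avoiding the disc. The monodromy around the disc is trivial. So $\phi_\lambda$ preserves the labels of such systems and the monodromy group of the complement of the system and the disc, while it conjugates the label of $e$ by the monodromy of $\lambda^{\pm1}$. Choose $\lambda$ so that $\phi_\lambda e$ has label $x$. For any $j$-cycle $\xi$ of $C_x(X_e)$, the cycle $\phi_\lambda\xi$ then bounds the cone with vertex $\phi_\lambda e$. It remains to prove that $\xi$ and $\phi_\lambda\xi$ are homologous in $C_x(X)$.

For a system $\tau$ of $C_x(X_e)$, let $\Lambda_\tau\subset\Lambda$ be the group of loops avoiding $\tau$. It fixes $\tau$. So the complex $Z=\bigoplus_\tau\ZZ[\Lambda/\Lambda_\tau]$ maps to $C_x(X)$ by $(\mu\Lambda_\tau,\tau)\mapsto\phi_\mu\tau$. The cycle $(\lambda-1)\xi$ lies in the kernel $N$ of the augmentation $Z\to C_x(X_e)$. So it suffices to prove $H_j(N)=0$.

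Let $\tau_s$ be $\tau$ without its last $s$ pairs. Filter $N$ by the kernels of the maps $\ZZ[\Lambda/\Lambda_\tau]\to\ZZ[\Lambda/\Lambda_{\tau_s}]$. If $\tau$ has at least $s\geq 1$ pairs, $\Lambda_{\tau_s}$ is the free product of $\Lambda_{\tau_{s-1}}$ and the free group on the loops $\mu_1,\mu_2$ given by the last pair of $\tau_{s-1}$. Hence the kernel of $\ZZ[\Lambda/\Lambda_{\tau_{s-1}}]\to\ZZ[\Lambda/\Lambda_{\tau_s}]$ is the free $\ZZ[\Lambda]$-module on $\mu_1-1$ and $\mu_2-1$, naturally in $\tau_s$. Forgetting one of the last $s$ pairs lowers the filtration. So the $s$-th graded quotient of $N$ is a sum of complexes $C_x(X_{\sigma e})$ with $\sigma$ of length $s$, shifted by $s$. Its $H_j$ vanishes by induction.
\end{proof}

\begin{block}
Fix a covering of degree $d$ of $\partial\Sigma$, and number its sheets over $I$. Let $M_n^G$ be the space of coverings of $\Sigma$, identified with the fixed one over $\partial\Sigma$, which are simply branched in $n$ points and have monodromy group $G$. It is a finite covering space of $\Conf_n(\Sigma)$. Adding two branch points labeled $x$ near $I$ defines a map $s_x:M_n^G\to M_{n+2}^G$.
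\end{block}

\begin{thm}\label{stab}
The map $s_x$ induces an isomorphism $H_i(M_n^G;\ZZ)\to H_i(M_{n+2}^G;\ZZ)$ for $n\geq 130i+140$.
\end{thm}
\begin{proof}
The group $\Br_n$ acts on the direct sum of the complexes $C_x(X)$, where $X$ runs over the fiber of $M_n^G$ over $P$. It acts transitively on the systems of $2q$ disjoint tethers at $I$, with stabilizer $\Br_{n-2q}$. Shapiro's lemma gives a spectral sequence with
\[
E^1_{q,i}=H_i(M^G_{n-2q}),\qquad q\geq 0.
\]
By Proposition~\ref{Cx}, $E^\infty_{q,i}=0$ if $n>130(q+i)+10$. The faces differ by braids which permute the pairs. These braids commute with $\Br_{n-2q}$ and fix the labels $x,\ldots,x$, so all faces induce $s_x$. Thus $d^1$ is $\pm s_x$ for odd $q$ and zero for even $q$.

We prove by induction on $i$ that $H_i(M^G_{n-2})\to H_i(M^G_n)$ is onto for $n>130i+10$ and injective for $n>130i+140$. Its cokernel and kernel are $E^2_{0,i}$ and $E^2_{1,i}$. So let $j$ be $i$ or $i+1$, and let $n>130j+10$. The higher differentials into $E^2_{j-i,i}$ come from terms with indices $(q,i')$, where $q+i'=j+1$ and $i'<i$. For even $q\geq 2$ the group $E^2_{q,i'}$ is a cokernel, which vanishes because $n-2q>130i'+10$. For odd $q\geq 3$ it is a kernel, which vanishes because $n-2q+2>130i'+140$. Hence $E^2_{j-i,i}=E^\infty_{j-i,i}=0$.
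\end{proof}

\begin{block}\label{known}
For $G=S_d$ the stable rational homology falls under the general theory of \cite{LL2}. We deduce the form we need from the following known results.
\begin{enumerate}
\item[(a)] The coverings of a disc with monodromy group $S_d$, with $n$ simple branch points, and identified with a given covering of the boundary of the same parity as $n$, form a nonempty connected space for large $n$ (\cite{Kl}; see also \cite[Section~3]{Ka}).
\item[(b)] For fixed $d$ and $i$ and large $n$, the map from this space to the configuration space of the disc is an isomorphism on $H_i(-;\QQ)$ \cite[Theorem~1.4.2]{LL1}.
\item[(c)] Let $R$ be the complex of $\QQ$-vector spaces with basis $(h;t_1,\ldots,t_q)$ in degree $q$, where $h\in S_d$ and the $t_l$ are transpositions, and with differential
\begin{multline*}
\sum_l(-1)^l\bigl[(t_lh;t_1,\ldots,t_{l-1},t_{l+1}^{t_l},\ldots,t_q^{t_l})\\
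-(h;t_1,\ldots,t_{l-1},t_{l+1},\ldots,t_q)\bigr].
\end{multline*}
Sending each basis element to $1$ gives $H_q(R)\cong\QQ$ for all $q\geq 0$. This is the computation of rational rack homology by Etingof and Gra\~na \cite[Section~4]{EG}, applied to the rack of transpositions and the module $\QQ[S_d]$.
\end{enumerate}
\end{block}

\begin{thm}\label{rat}
Suppose that $n$ has the same parity as the product of the boundary monodromies. If $n\geq 130i+140$, then $M_n^{S_d}\to\Conf_n(\Sigma)$ is an isomorphism on $H_i(-;\QQ)$.
\end{thm}
\begin{proof}
Let $U$ be the composite of the maps $s_x$ for $x=(1\,2),\ldots,(1\,d)$. By Theorem~\ref{stab} and the stability of $H_i(\Conf_n(\Sigma))$ for $n\geq 2i$ \cite{Se}, we may pass to the direct limit under $U$.

Choose $\Gamma$ disjoint from $I$ with a single region, a disc. The action of $\Br_n$ on $Q$ gives spectral sequences converging to the homology of $M_n^{S_d}$ and of $\Conf_n(\Sigma)$. In the first one, $E^1_{p,*}$ is a sum indexed by the ways of putting $p$ points on $\Gamma$ and extending the boundary covering over a neighborhood of $\Gamma$. For each arc this extension is given by the transport $h$ along its left side and the labels $t_1,\ldots,t_q$ of its points, read along that side. The two faces at a point change these data as in \ref{known}(c). The summand is the homology of a space of coverings of the disc, with $n-p$ branch points and with given boundary covering of the right parity.

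The map $U$ makes the monodromy group of the disc equal to $S_d$. So by \ref{known}(a) and (b), in the limit each summand becomes the stable rational homology $H$ of the configuration spaces of the disc, and the faces act on $H$ as the identity. The limiting $E^1$ page is therefore $H\otimes R\otimes\cdots\otimes R$, with one factor $R$ for each arc. For $\Conf_n(\Sigma)$ one replaces $R$ by the complex with $\QQ$ in each degree and zero differential. By \ref{known}(c) the map of $E^2$ pages is an isomorphism.
\end{proof}

\section{The case of projective curves}
For a partition $\underline e$ of $d$, let $|\underline e|$ be $d$ minus the number of its parts.

\begin{thm}\label{main}
Let $Y$ be a smooth, connected, projective complex curve of genus $\geq 1$. Let $d\geq 2$ and $k\geq 0$, and let $\mathbf e=(\underline e^1,\ldots,\underline e^k)$ be partitions of $d$ such that $n+\sum_l|\underline e^l|$ is even. If $n\geq 130i+140$, the branch map induces an isomorphism
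\[
H_i(\mathcal H^0_{d,n,\mathbf e}(Y);\QQ)\longrightarrow H_i(\Conf_{n,k}(Y);\QQ).
\]
\end{thm}
\begin{proof}
For a nonempty finite covering of a connected space, let $\mathcal V$ be the local system of rational linear combinations of the points of a fiber with coefficient sum zero. By transfer, the covering is an isomorphism on $H_i(-;\QQ)$ exactly when $H_i$ of the base with coefficients in $\mathcal V$ vanishes.

First let $k\geq 1$. Fix the $k$ labeled points, and let $\Sigma$ be the complement of small open discs around them. Choose a covering of $\partial\Sigma$ of type $\mathbf e$. Then $M_n^{S_d}$ covers the restriction of the Hurwitz space to $\Conf_n(\Sigma)$. So the Hurwitz space is nonempty, and the restriction of its local system $\mathcal V$ is a direct summand of that of $M_n^{S_d}$. By Theorem~\ref{rat}, $\mathcal V$ has no homology in degrees $\leq i$ on the fibers of $\Conf_{n,k}(Y)\to\Conf_{0,k}(Y)$. The Leray--Serre spectral sequence gives the result.

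Now let $k=0$ and fix $y\in Y$. The configurations containing $y$ form a smooth divisor $\Conf_{n-1}(Y-y)$, with complement $\Conf_n(Y-y)$. The Gysin sequence contains
\begin{multline*}
H_i(\Conf_n(Y-y);\mathcal V)\longrightarrow H_i(\Conf_n(Y);\mathcal V)\\
\longrightarrow H_{i-2}(\Conf_{n-1}(Y-y);\mathcal V).
\end{multline*}
The outer terms belong to coverings whose monodromy around the fixed point $y$ is trivial or a transposition, respectively. Both vanish by the previous paragraph, and hence so does the middle term.
\end{proof}

\begin{rem}\label{sharp}
Let $g\geq 2$ and $k=0$, and let $n\geq 140$ be even. The Euler characteristic $\binom{2-2g}{n}$ of $\Conf_n(Y)$ is nonzero, and the branch map has degree greater than one. So it fails to be an isomorphism on $H_i(-;\QQ)$ for some $i\leq 2n$. Thus $130i+140$ cannot be replaced in Theorem~\ref{main} by a function of $i$ of sublinear growth.
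\end{rem}

\end{document}
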